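\documentclass[oneside,a4paper,12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\parbf}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Riemannian limits of polyhedral CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
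\maketitle

\begin{abstract}
We determine which balls in Hadamard manifolds are Gromov--Hausdorff limits of polyhedral CAT(0) spaces of unrestricted dimension.
The answer is a pointwise condition on the curvature tensor.
It holds for complex hyperbolic spaces, fails for the quaternionic hyperbolic plane, and allows the curvature operator to have positive eigenvalues.

The approximations are built from \emph{thin extensions}, which trade curvature for extra dimensions.
The obstruction comes from a Gauss equation for harmonic maps to arbitrary polyhedral CAT(0) spaces; it is proved in an appendix.
\end{abstract}

\section{Introduction}

A complete length space is called \emph{polyhedral} if it has a locally finite triangulation by Euclidean simplices.
By a \emph{Hadamard ball} we mean a compact Riemannian manifold with boundary that has nonpositive sectional curvature and is the diffeomorphic image of a closed ball about the origin under an exponential map.
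Closed balls in Hadamard manifolds are examples; so are small balls in any nonpositively curved manifold.
Every Hadamard ball is $\CAT(0)$.

We write $R(x,y)=R(x,y,x,y)$ for the unnormalized sectional curvature of a curvature tensor $R$.
Two symmetric bilinear forms $A$ and $B$ define a curvature tensor by
\[(A\wedge B)(x,y)=\tfrac12 A(x,x)B(y,y)+\tfrac12 A(y,y)B(x,x)-A(x,y)B(x,y).\]
Let us say that a curvature tensor $R$ on a vector space $V$ is of \emph{minimal type} if for \emph{every} inner product $\gamma$ on $V$ it can be written as a finite sum
\[R=\sum_\alpha A_\alpha\wedge A_\alpha,\qquad \tr_\gamma A_\alpha=0.\]
In other words, whichever inner product is chosen, $R$ satisfies the Gauss equation of a minimal submanifold of a Euclidean space.

\begin{theorem}\label{thm:main}
For a Hadamard ball $M$ of dimension $n\ge2$, the following conditions are equivalent.
\begin{enumerate}[(a)]
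\item $M$ is a Gromov--Hausdorff limit of compact polyhedral $\CAT(0)$ spaces.
\item For any $\eps>0$, every finite subset of $M$ can be mapped to a polyhedral $\CAT(0)$ space so that the distances change by at most $\eps$.
\item The curvature tensor of $M$ is of minimal type at every point.
\end{enumerate}
\end{theorem}

It follows that a Hadamard manifold is a pointed limit of polyhedral $\CAT(0)$ spaces if and only if its curvature is everywhere of minimal type.
We put no restriction on the dimension of the polyhedral spaces, and our construction does not control it.

Some linear algebra turns the theorem into the following examples.

\begin{corollary}\label{cor}
Call a Hadamard ball \emph{approximable} if it meets the conditions above.
\begin{enumerate}[(a)]
\item No ball in the quaternionic hyperbolic plane is approximable.
In particular, this plane has a finite subset that cannot be embedded almost isometrically in polyhedral $\CAT(0)$ spaces.
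\item All Hadamard balls of dimension at most $3$ and all balls in complex hyperbolic spaces are approximable.
In each dimension $n\ge4$ there is a negatively curved Hadamard ball that is not.
\item There is an approximable $4$-dimensional Hadamard ball whose curvature operator has a positive eigenvalue at every point.
\end{enumerate}
\end{corollary}

\parbf{Motivation.}
Riemannian manifolds and polyhedra are the two main sources of $\CAT(0)$ spaces, and one would like to know whether the first kind can be approximated by the second.
Dmitri Burago and Sergei Ivanov asked which smooth manifolds admit such approximations;
they state the problem for Finsler metrics and then point out its Riemannian version \cite[Problem 5]{BI}.
Theorem~\ref{thm:main} solves the Riemannian version, with approximation understood in the Gromov--Hausdorff sense.

The closest earlier work is by Anton Petrunin \cite{petrunin}; it concerns Lipschitz approximation by polyhedral spaces of the \emph{same} dimension.
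He found that a bound on the so-called cosectional curvature is necessary, and that a strict bound is sufficient locally, as well as globally under topological assumptions.
Lower bounds are treated there in detail and upper bounds are sketched in \cite[Section 3]{petrunin}.
The positive statements in \ref{cor}(b) belong to this circle of results.
Nonpositive cosectional curvature implies that the curvature operator is nonpositive.
So \ref{cor}(c) shows that his condition stops being necessary once the approximating spaces may collapse, while \ref{cor}(a) shows that an obstruction remains.

Obstructions of a global nature are also known.
Michael Davis, Boris Okun, and Fangyang Zheng \cite{DOZ} proved that certain closed locally symmetric manifolds carry no nonpositively curved polyhedral metric.
Such arguments rely on the fundamental group and do not apply to balls.

\parbf{About the proofs.}
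To construct approximations, we replace $M$ by a thin convex body of one dimension more.
This subtracts from the curvature a tensor of the form $A\wedge A$, where $A$ varies across the thin direction.
A convexity argument shows that finitely many such steps make the cosectional curvature negative; see Section~\ref{sec:thin}.
The resulting body is triangulated in Appendix~\ref{app:triang}.

To get the obstruction, we approximate a harmonic map to $M$ by harmonic maps to polyhedral spaces.
By Appendix~\ref{app:gauss}, the latter satisfy the same Gauss equation as harmonic maps to a Euclidean space.
One side of this equation is linear in the pullback metric, so it passes to the limit.

\section{Thin extensions}\label{sec:thin}

Here is an informal picture.
Take a thin lens foliated by almost isometric copies of a given manifold.
For the lens to be convex, the second fundamental form $A_t$ of the leaves should grow from negative definite at the bottom to positive definite at the top.
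If it grows fast, then the curvature across the leaves is very negative, and only the curvature $R-A_t\wedge A_t$ along the leaves matters.

Let us fix notation; $I$ denotes the standard inner product.
Let $\cC$ be the convex cone of curvature tensors generated by
\[(\xi^2\wedge\eta^2)(x,y)=\tfrac12\bigl(\xi(x)\eta(y)-\xi(y)\eta(x)\bigr)^2,\]
where $\xi$ and $\eta$ are covectors.
It is closed, it spans the space of curvature tensors, and it is preserved by linear pullbacks.
We have $A\wedge B\in\cC$ if $A,B\ge0$, and $A\wedge B\in\Int\cC$ if $A,B>0$.
We write $R\prec Q$ if $Q-R\in\Int\cC$.
The condition $R\prec0$ means \emph{negative cosectional curvature} in the sense of \cite{petrunin}.

Let $\cM_\gamma$ be the convex cone generated by the tensors $A\wedge A$ with $\tr_\gamma A=0$.
It is closed since the scalar curvature of such a generator is $-|A|_\gamma^2$.
The tensors of minimal type form the closed cone $\cM=\bigcap_\gamma\cM_\gamma$.
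Note that
\[-\cC\subset\cM.\]
Indeed, in a generator of $\cC$ we may take $\xi$ and $\eta$ to be $\gamma$-orthogonal; then $A=\xi\otimes\eta+\eta\otimes\xi$ is traceless and $A\wedge A=-2\,\xi^2\wedge\eta^2$.

Suppose a Riemannian metric $g$ and a smooth function $\rho$ are given on an open set in~$\RR^m$.
The set $N=\{\rho\le0\}$ with its length metric is called a \emph{body} if it is compact and connected, $\min\rho<0$, and $\Hess_g\rho>0$ on $N$.
All critical points of $\rho$ in $N$ are nondegenerate minima, so $d\rho\ne0$ on $\partial N$ and $N$ is diffeomorphic to a ball.
The curvature tensor of $g$ is denoted by $R^N$.

A body $N'\subset N\times\RR^k$, $k\ge0$, is called an \emph{$\eps$-extension} of $N$ if the projection $N'\to N$ is onto and changes distances by at most $\eps$.
Functions and covariant tensors are pulled back by coordinate projections without change of notation.

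\begin{proposition}\label{prop:thin}
Let $M$ be a Hadamard ball with curvature of minimal type.
Then $M$ is a Gromov--Hausdorff limit of bodies $N$ such that $R^N\prec0$.
\end{proposition}

For lower bounds, it is known that collapse can destroy a bound on the curvature operator; see the paper of John Lott \cite{lott}.
We prove the proposition after two lemmas. In both, $A_t=A+tP$.

\begin{lemma}\label{lem:step}
Let $N$ be a body and $Q$ a continuous field of curvature tensors such that $R^N\prec Q$.
Let $A$ and $P$ be smooth fields of symmetric forms with $-P\le A\le P$.
Then for any $\eps>0$ there is an $\eps$-extension $N'$ and a smooth function $t\colon N'\to(-2,2)$ such that
\[R^{N'}\prec Q-A_t\wedge A_t.\]
\end{lemma}

\begin{proof}
Subtracting a small multiple of $g\wedge g$ from $Q$ and adding a much smaller multiple of $g$ to $P$, we may assume that $-P<A<P$.

Set $\phi(t)=\eta\, t^2/(4-t^2)$; note that $\phi''\ge\eta/2$.
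If $1\le|t|<2$, then $\phi'(t)A_t\ge0$.
Therefore we can fix a small $\eta>0$ so that
\begin{equation}\label{eq:hess}
\Hess\rho+\phi'(t)A_t\ge\tfrac12\Hess\rho\qquad\text{for all }|t|<2.
\end{equation}
For small $w>0$, introduce a new coordinate $z=wt$ and set
\[g_z=g+2zA+\tfrac{z^2}{w}P,\qquad g'=g_z+dz^2,\qquad\rho'=\rho+w\phi(t),\qquad N'=\{\rho'\le0\}.\]
On each leaf $z=\mathrm{const}$ we have $g_z=g+O(w)$ in $C^2$, and the second fundamental form of the leaf is $\frac12\partial_zg_z=A_t$.

The set $N'$ is compact and contains $N\times\{0\}$; it consists of vertical segments of length $O(w)$ through this subset.
Hence the projection $N'\to N$ is onto and changes distances by $O(w)$.
Along the leaves, $\Hess_{g'}\rho'$ equals $\Hess_{g_z}\rho+\phi'A_t$.
Its mixed part is $-A_t(\nabla\rho,\cdot)$, which is bounded, and its $zz$-component is $\phi''/w$.
By \eqref{eq:hess}, this Hessian is positive definite for small~$w$; so $N'$ is a body.

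The Gauss, Codazzi, and Riccati equations give
\[Q-A_t\wedge A_t-R^{N'}=Q-R^N+\tfrac2w\,P\wedge dz^2+E+O(w),\]
where $E$ is bounded and each of its nonzero components has an index $z$.
Pull this tensor back by the linear map $(x,z)\mapsto(x,\sqrt w\,z)$, which preserves $\Int\cC$.
As $w\to0$, the result converges uniformly to
\[T=Q-R^N+2\,P\wedge dz^2.\]

It remains to check that $T\in\Int\cC$.
Suppose a linear function $\Theta$ is nonnegative on $\cC$ and $\Theta(T)=0$.
Then $\Theta$ vanishes on $\xi^2\wedge\zeta^2$ and on $\xi^2\wedge dz^2$ for all covectors $\xi,\zeta$ of~$N$.
Every generator of $\cC$ can be written as $\xi^2\wedge(\zeta+s\,dz)^2$.
The value of $\Theta$ on it is a nonnegative polynomial in $s$ of degree at most two, with no constant or quadratic term.
Hence $\Theta=0$.
\end{proof}

\begin{lemma}\label{lem:algebra}
Suppose a linear function $\Theta$ is nonnegative on $\cC$ and $\Theta(R)>0$ for some $R\in\cM$.
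Then there are symmetric forms $A$ and $P$ such that $-P\le A\le P$ and $\Theta(A_t\wedge A_t)>0$ for all $t$.
\end{lemma}

\begin{proof}
Since $I\wedge I\in\Int\cC$, we may assume that $\Theta(I\wedge I)=1$.
Set $\ell(A)=\Theta(A\wedge I)$.
It is enough to find $A$ with $\ell(A)=0$ and $\Theta(A\wedge A)>0$; then a large multiple of $I$ serves as $P$.

Assume there is no such form.
Considering $A-\ell(A)I$, we get $\Theta(A\wedge A)\le\ell(A)^2$ for every $A$.
Since $\ell(A)\ge0$ for $A\ge0$, there is an orthonormal basis in which $\ell(A)=\sum c_jA(e_j,e_j)$ with $c_j\ge0$.
Given $\eta\in(0,1)$, let $\gamma$ be the inner product with orthonormal basis $\sqrt{c_j+\eta}\,e_j$, and write $R=\sum A_\alpha\wedge A_\alpha$ with $\tr_\gamma A_\alpha=0$.
Then $\ell(A_\alpha)=-\eta\tr A_\alpha$ and
\[\eta\sum_\alpha|A_\alpha|^2\le\sum_{\alpha,i,j}(c_j+\eta)A_\alpha(e_i,e_j)^2=-\sum_{i,j}(c_j+\eta)R(e_i,e_j).\]
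The right-hand side is bounded independently of $\eta$.
Therefore
\[\Theta(R)\le\eta^2\sum_\alpha(\tr A_\alpha)^2=O(\eta),\]
which is a contradiction for small $\eta$.
\end{proof}

\begin{proof}[Proof of \ref{prop:thin}]
Let $n=\dim M$.
We consider bodies in $\RR^n\times\RR^k$ for all $k\ge0$, and view tensors on $\RR^n$ as constant fields on them.
A curvature tensor $S$ on $\RR^n$ will be called \emph{removable} if it has the following property:
whenever a body $N$, a continuous field $Q$, and a continuous function $\chi\ge0$ satisfy
\[R^N\prec Q+\chi S,\]
for any $\eps>0$ there is an $\eps$-extension $N'$ with $R^{N'}\prec Q$.

Let $\cK$ be the set of removable tensors.
It contains $-\cC$; in this case take $N'=N$.
It is a convex cone since summands can be removed one after another.
It is closed since bodies are compact and $\prec$ is an open condition.

The defining property also holds for any continuous map $S\colon N\to\Int\cK$ in place of a constant tensor.
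Indeed, a partition of unity presents such a map as a finite sum $\sum\chi_iS_i$ with $S_i\in\cK$ and continuous $\chi_i\ge0$.

Let us show that
\begin{equation}\label{eq:MK}
\cM\subset\cK.
\end{equation}
Assume the contrary.
Both cones contain the open set $-\Int\cC$, so $\partial\cK$ meets $\Int\cM$.
The boundary points with a unique supporting hyperplane are dense in $\partial\cK$.
Choose such a point $S\in\partial\cK\cap\Int\cM$ and a linear function $\Theta\ne0$ with $\Theta(S)=0$ and $\Theta\le0$ on~$\cK$.
Then $\Theta$ is nonnegative on $\cC$ and takes a positive value on $\cM$.
Let $A$ and $P$ be provided by \ref{lem:algebra}.

The tangent cone of $\cK$ at $S$ is the half-space $\{\Theta\le0\}$.
Therefore, after multiplying $A$ and $P$ by a small positive number, we get
\[S-A_t\wedge A_t\in\Int\cK\qquad\text{for all }t\in[-2,2].\]
The same holds for some $S'\notin\cK$ close to $S$.

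Now suppose $R^N\prec Q+\chi S'$.
We may assume that $\chi$ is smooth and positive.
Apply \ref{lem:step} to the fields $Q+\chi S'$, $\sqrt\chi\,A$, and $\sqrt\chi\,P$.
We get an extension $N'$ with
\[R^{N'}\prec Q+\chi\,(S'-A_t\wedge A_t).\]
The expression in parentheses is a continuous map $N'\to\Int\cK$, so it can be removed by a further extension.
Hence $S'$ is removable; this contradiction proves \eqref{eq:MK}.

In normal coordinates, $M$ is a body with $\rho=r^2-r_0^2$, where $r$ is the distance to the center and $r_0$ is the radius.
For small $\eta>0$, set $\psi=\eta\rho$.
The metric $e^{2\psi}g$ defines a body $M_\eta$ close to $M$, and
\[R^{M_\eta}=e^{2\psi}\bigl(R^M-2\,g\wedge(\Hess\psi-d\psi^2+\tfrac12|d\psi|^2g)\bigr).\]
The form in the inner parentheses is positive definite.
By \eqref{eq:MK}, $R^{M_\eta}$ takes values in $\Int\cK$.
So does $S=R^{M_\eta}+\eta'\,I\wedge I$ for small $\eta'>0$.
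Since $R^{M_\eta}\prec S$, removing $S$ produces the required body.
\end{proof}

\section{Proofs}

For a locally Lipschitz map $u$ from a Euclidean domain to a $\CAT(0)$ space, $g_u$ denotes the pullback metric and $E(u)=\int\tr g_u$ the energy.
The facts about harmonic maps used below are listed in Appendix~\ref{app:gauss}.
Given a field $g$ of symmetric forms on a domain in $\RR^n$, define a distribution with values in curvature tensors by
\[\cG(g)(x,y)=\partial_x\partial_y\,g(x,y)-\tfrac12\partial_x^2\,g(y,y)-\tfrac12\partial_y^2\,g(x,x);\]
here $x$ and $y$ are constant vectors.
If $v$ is a smooth map to a Riemannian manifold, then $\cG(g_v)(x,y)=\partial_y\langle\nabla_x\partial_xv,\partial_yv\rangle-\partial_x\langle\nabla_y\partial_xv,\partial_yv\rangle$.
Therefore
\begin{equation}\label{eq:smooth}
\cG(g_v)=v^*R+\nabla dv\wedge\nabla dv.
\end{equation}
For a vector-valued form $H$, we write $H\wedge H=\sum H_\alpha\wedge H_\alpha$, where $H_\alpha$ are its components in an orthonormal basis.

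\begin{proof}[Proof of \ref{thm:main}]
The implication (a)$\Rightarrow$(b) is evident, and (c)$\Rightarrow$(a) follows from \ref{prop:thin} and \ref{prop:triang}.

Assume (b).
Using finite nets, we get polyhedral $\CAT(0)$ spaces $\cP_k$ and Borel maps $f_k\colon M\to\cP_k$ with finite image that change distances by at most $\delta_k^2$, where $0<\delta_k\to0$.
Let $D\subset\RR^n$ be the open unit ball and $v$ a smooth harmonic map from a neighborhood of $\bar D$ to the interior of $M$.
We will construct harmonic maps $u_k\colon D\to\cP_k$ such that $g_{u_k}\to g_v$ as distributions, along a subsequence.

\emph{Boundary values.}
Let $\vartheta_k$ be a standard mollifier at scale $\delta_k$.
For $x\in\bar D$, let $\mu_x$ be the pushforward of $\vartheta_k(x-y)\,dy$ by $f_k\circ v$, and let $v_k(x)$ be the barycenter of $\mu_x$.
Evidently $d(v_k,f_k\circ v)\to0$ uniformly.

If $\phi$ is a 1-Lipschitz function on $\cP_k$, then $\phi\circ f_k$ is $\delta_k^2$-close to the 1-Lipschitz function $p\mapsto\inf_q\{\phi\circ f_k(q)+d(p,q)\}$ on $M$.
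So for any unit vector $\xi$,
\[\Bigl|\partial_\xi\int\phi\,d\mu_x\Bigr|\le\vartheta_k*|\partial_\xi v|+\delta_k^2\,\|\nabla\vartheta_k\|_{L^1}\le|\partial_\xi v|+C\delta_k,\]
where $C$ is independent of $\phi$ and $k$.
The barycenter map is 1-Lipschitz for the Wasserstein distance $W_1$ \cite[Theorem 6.3]{sturm}.
By Kantorovich duality, the maps $v_k$ are $L$-Lipschitz for a fixed $L$, and $\limsup E(v_k)\le E(v)$.

\emph{Harmonic maps.}
Let $u_k$ be the harmonic map that agrees with $v_k$ on $\partial D$.
Then $\limsup E(u_k)\le E(v)$, and the maps $u_k$ are uniformly Lipschitz on compact subsets of $D$.
For $x_0\in\partial D$, the maximum principle gives
\[d\bigl(u_k(x),v_k(x_0)\bigr)^2\le2L^2(1-\langle x,x_0\rangle),\]
since the left-hand side is subharmonic and the inequality holds on $\partial D$.
Hence the maps $u_k$ are equicontinuous on $\bar D$.
We may assume that $g_{u_k}\to g_\infty$ weakly-$*$ in $L^\infty_{\mathrm{loc}}(D)$.

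For $y\in\cP_k$, choose $\pi_k(y)\in M$ that minimizes $p\mapsto d(y,f_k(p))$.
At bounded distance from $f_k(M)$ we have, uniformly,
\[d(\pi_k(y),\pi_k(y'))\le d(y,y')+o(1).\]
Indeed, in an ultralimit of the spaces $\cP_k$, the ball $M$ becomes a closed convex subset of a $\CAT(0)$ space, and $\pi_k$ becomes the closest point projection to it.
So a subsequence of $\pi_k\circ u_k$ converges uniformly to a continuous map $\hat v\colon\bar D\to M$.
This map is locally Lipschitz in $D$ and agrees with $v$ on $\partial D$.
Passing to the limit in the inequality
\[d(u_k(x),u_k(x+\xi))^2\le\int_0^1g_{u_k}(x+t\xi)(\xi,\xi)\,dt,\]
which holds for almost all $x$, we get $g_{\hat v}\le g_\infty$.
Thus $E(\hat v)\le\int\tr g_\infty\le E(v)$.
Since $M$ is nonpositively curved and convex, $v$ is the unique energy minimizer with its boundary values.
Therefore $\hat v=v$ and $g_\infty=g_v$.

\emph{Curvature.}
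By \ref{thm:gauss}, each $\cG(g_{u_k})$ is a locally integrable function with values in the closed convex cone $\cM_I$.
Since $\cG$ is linear, the smooth field $\cG(g_v)$ takes values in $\cM_I$ as well.

Choose an interior point $p\in M$ and a linear isomorphism $\Lambda\colon\RR^n\to \mathrm{T}_pM$.
A map $v=\exp_p(\eps w)$ is harmonic if $\Delta w+\eps\,\Gamma(\eps w)(dw,dw)=0$, where $\Gamma$ stands for the Christoffel symbols in normal coordinates.
Since $\Gamma(0)=0$, for small $\eps$ the implicit function theorem in $C^{2,\alpha}(2D)$ gives a solution $w=\Lambda+O(\eps^2)$; it is smooth in the interior.
We have $\nabla dv=O(\eps^3)$, and \eqref{eq:smooth} gives
\[\cG(g_v)=\eps^4\,\Lambda^*R_p+o(\eps^4).\]
Hence $\Lambda^*R_p\in\cM_I$.
Since $\Lambda$ is arbitrary, $R_p$ is of minimal type.
By continuity the same holds on $\partial M$.
\end{proof}

\begin{proof}[Proof of \ref{cor}]
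For an orthogonal complex structure $J$ on $\RR^n$, set
\[\omega_J(x,y)=\langle Jx,y\rangle,\qquad\tau_J(R)=\sum_{i,j}R(e_i,Je_i,e_j,Je_j),\qquad\Sc R=\sum_{i,j}R(e_i,e_j).\]
For a 2-form $\omega$, denote by $\omega^2$ the curvature tensor with sectional curvature $\omega(x,y)^2$; explicitly,
\[3\,\omega^2(x,y,z,w)=2\,\omega(x,y)\omega(z,w)+\omega(x,z)\omega(y,w)-\omega(x,w)\omega(y,z).\]
If $J'$ is another orthogonal complex structure that anticommutes with $J$, then direct substitution gives
\[\tau_J(A\wedge A)=2\langle A,J^*A\rangle,\quad\tau_J(3\omega_J^2)=2n^2+2n,\quad\tau_J(3\omega_{J'}^2)=-2n,\quad\Sc\omega_J^2=n.\]

Let $\{J_a\}$ be one complex structure, or the three complex structures of a quaternionic structure.
The operator $A\mapsto A+\sum J_a^*A$ is a positive multiple of an orthogonal projection.
Since $\Sc(A\wedge A)=-|A|^2$ for traceless $A$, we get
\begin{equation}\label{eq:sampson}
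\sum_a\tau_{J_a}(R)-2\Sc R\ge0\qquad\text{for all }R\in\cM.
\end{equation}
This is the algebra behind the Bochner formulas of Joseph Sampson \cite{sampson} and Kevin Corlette~\cite{corlette}.

\emph{(a).}
The quaternionic hyperbolic plane has $n=8$ and $R=-I\wedge I-3\sum\omega_{J_a}^2$.
The left-hand side of \eqref{eq:sampson} equals $-6n^2+2n(n+8)<0$.

\emph{(b).}
In dimension at most 3 all 2-forms are simple; diagonalizing the curvature operator, we get $R\in-\cC$.
For even $n\ge4$, set $R_s=-I\wedge I+s\,\omega_J^2$.
The complex hyperbolic space has curvature $R_{-3}$.
It is a negative multiple of the average of $\xi^2\wedge(J^*\xi)^2$ over unit covectors $\xi$, so it lies in $-\cC$.

For $R_s$, the left-hand side of \eqref{eq:sampson} equals $\frac23n(n-2)(s+3)$.
So if a metric $g$ has curvature $R_s$ with $s<-3$ at some point, then a small ball about this point is negatively curved and not approximable.
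In odd dimensions, use the metric $dz^2+\cosh^2z\cdot g$; its slice $z=0$ is totally geodesic.

\emph{(c).}
Let $n=4$.
The average of $\sigma^2$ over all unit simple 2-forms $\sigma\perp\omega_J$ equals $-\frac5{24}R_{3/5}$;
to see this, split $\sigma$ into its self-dual and anti-self-dual parts, which run over a circle and a sphere.
In particular, $R_{3/5}\in-\cC$.

A linear function that is nonnegative on $\cC$ is given by a quadratic form on 2-forms that is nonnegative on the simple ones.
In dimension 4, this quadratic form can be chosen positive semidefinite \cite{thorpe}.
If the function vanishes at $R_{3/5}$, then the form vanishes on $\omega_J^\perp$, and so the function is a multiple of $\tau_J$.
Since $\tau_J(R_s)=\frac{40}3s-8$, it follows that $\{\tau_J=0\}$ is the only supporting hyperplane of $-\cC$ at $R_{3/5}$.

If $J^*A=A$ and $|A|=1$, then $\tau_J(A\wedge A)=2$.
Hence there is $\eps>0$ such that $R-\eps\,A\wedge A\prec0$ for all such $A$ and all $R$ sufficiently close to $R_{3/5}$.
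For any inner product $\gamma$, one of these forms $A$ is $\gamma$-traceless.
Thus all tensors close to $R_{3/5}$ are of minimal type.
It remains to take a small ball about a point with curvature $R_s$, where $s$ is slightly larger than $\frac35$.
Its sectional curvature is negative, and $\tau_J(R_s)>0$ means that the curvature operator is positive on $\omega_J$.
\end{proof}

\appendix
\section{Gauss equation for harmonic maps}\label{app:gauss}

Here we show that the singularities of a polyhedral target add nothing to \eqref{eq:smooth}, provided that the map is harmonic.

Bochner formulas for singular targets go back to Mikhael Gromov and Richard Schoen \cite{GS}.
Their method was extended by Georgios Daskalopoulos and Chikako Mese \cite{DM}, and by Christine Breiner, Ben Dees, and Chikako Mese \cite{BDM}.
These papers bound the size of the singular set for buildings and related complexes.
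The argument below needs no such bound and applies to all polyhedral $\CAT(0)$ spaces.

\parbf{Harmonic maps.}
A map $u$ from a domain $\Omega\subset\RR^n$ to a complete $\CAT(0)$ space is \emph{harmonic} if it locally minimizes energy.
Its pullback metric $g_u$ is a field of nonnegative symmetric forms; $g_u(\xi,\xi)$ is almost everywhere the squared speed of $u$ in the direction~$\xi$.
We use the following facts; see \cite[Chapter 2]{KS} and \cite[Proposition 2.2]{GS}.
\begin{itemize}
\item The Dirichlet problem on a ball has a unique solution.
It is locally Lipschitz, with a constant bounded in terms of $n$, the energy, and the distance to the boundary.
\item If $u$ and $u'$ are harmonic, then $d(u,u')^2$ is subharmonic.
\item If $u$ is harmonic and $q$ is a point, then $\Delta\, d(u,q)^2\ge2\tr g_u$.
\end{itemize}

\begin{lemma}\label{lem:fine}
If $u$ is harmonic, then $g_u(\xi,\xi)$ is subharmonic for every $\xi$, and $g_u\in W^{1,2}_{\mathrm{loc}}$.
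Moreover, $g_u$ has a representative $g$ such that each $g(\xi,\xi)$ is upper semicontinuous and
\[d(u(x),u(x+\xi))^2=g(x)(\xi,\xi)+o(|\xi|^2)\]
at every point $x\in\Omega$.
\end{lemma}

\begin{proof}
The functions $x\mapsto t^{-2}d(u(x),u(x+t\xi))^2$ are subharmonic and locally uniformly bounded.
As $t\to0$, they converge almost everywhere to $g_u(\xi,\xi)$.
So the limit is a locally bounded subharmonic function.
Therefore it lies in $W^{1,2}_{\mathrm{loc}}$, and its averages over shrinking balls decrease to an upper semicontinuous representative.
This defines $g(x)$ for every $x$.

Fix $x$ and consider the equi-Lipschitz functions $f_t(\xi)=t^{-2}d(u(x),u(x+t\xi))^2$ on the unit sphere.
Estimating lengths along almost all nearby parallel segments and using semicontinuity, we get $\limsup_{t\to0}f_t(\xi)\le g(x)(\xi,\xi)$.
On the other hand, the average of $\Delta\, d(u,u(x))^2$ over any small ball centered at $x$ is at least $2\tr g(x)$.
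So the average of $f_t$ is at least $\frac1n\tr g(x)$, which is the average of $g(x)(\xi,\xi)$.
Hence $f_t\to g(x)$ uniformly.
\end{proof}

\parbf{Polyhedral targets.}
Let $u\colon\Omega\to\cP$ be a harmonic map to a triangulated polyhedral $\CAT(0)$ space.
For a simplex $\sigma$, denote by $\Sigma_\sigma$ the inverse image of its relative interior.
Near an interior point of $\sigma$, the space $\cP$ is isometric to $\RR^{\dim\sigma}\times K$, where $K$ is the cone over the link of $\sigma$.
So near any point of $\Sigma_\sigma$ we can write $u=(u_\sigma,w)$.
Both components are harmonic; in particular, $u_\sigma$ is smooth.

Define the \emph{Hessian} of $u$ by $H=\nabla du_\sigma$ on $\Sigma_\sigma$.
It is traceless.
Since $\tr g_w$ is subharmonic, $\Delta\tr g_u\ge\Delta|du_\sigma|^2=2|\nabla du_\sigma|^2$ near $\Sigma_\sigma$.
Thus the Radon measure $\Delta\tr g_u$ dominates $2|H|^2$, and $|H|\in L^2_{\mathrm{loc}}$.

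\begin{theorem}\label{thm:gauss}
For any harmonic map $u$ from a Euclidean domain to a polyhedral $\CAT(0)$ space,
\[\cG(g_u)=H\wedge H\]
in the sense of distributions.
\end{theorem}

\begin{proof}
We prove the identity near each point of $\Sigma_\sigma$ by induction on the number of simplices containing $\sigma$.
If $\sigma$ is maximal, it is a case of \eqref{eq:smooth}.

In general, shrink $\Omega$ so that $u=(u_\sigma,w)$ as above.
Then $\Sigma=\Sigma_\sigma$ is the closed set sent by $w$ to the tip of $K$.
Let $g$ be the representative of $g_w$ provided by \ref{lem:fine}.
Each point of $\Omega$ lies in $\Sigma_\tau$ for some $\tau\supset\sigma$.
Near this point $u_\tau=(u_\sigma,w_\tau)$, where $w_\tau$ is a smooth map to a Euclidean space.
Set $h=\nabla dw_\tau$ on $\Sigma_\tau$; note that $|h|\le|H|$, and $h=0$ on $\Sigma$.
After subtracting \eqref{eq:smooth} for $u_\sigma$, the required identity becomes
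\[\cG(g)=h\wedge h,\]
and it holds outside $\Sigma$ by the induction hypothesis.
It is enough to check it on an orthonormal pair of vectors, which we call $e_1,e_2$.

\emph{Two differential forms.}
From now on, $d$ is the exterior derivative in the variables $x_1,x_2$ only, and 2-forms are identified with functions.
Let $\lambda$ be the least eigenvalue of the matrix $(g_{ij})_{i,j\le2}$.
Set
\begin{gather*}
e=g_{11}+g_{22},\qquad\Phi=g_{11}-g_{22}+2i\,g_{12},\\
\alpha=\tfrac12\sum_{j=1,2}(\partial_2g_{1j}-\partial_1g_{2j})\,dx_j,\qquad\theta=\frac{\im(\bar\Phi\,d\Phi)}{4e},
\end{gather*}
with $\theta=0$ where $e=0$.
Then $d\alpha=\cG(g)(e_1,e_2)$.

The component of $u$ normal to $\tau$ is constant on $\Sigma_\tau$.
So $g=g_{w_\tau}$ almost everywhere on $\Sigma_\tau$.
Since both are Sobolev functions, their first derivatives also agree almost everywhere on this set.
With $Z=\partial_1w_\tau+i\,\partial_2w_\tau$ and the complex bilinear dot product, we get there
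\[e=|Z|^2,\qquad\Phi=Z\cdot Z,\qquad\alpha=\tfrac12\im(\bar Z\cdot dZ),\qquad\theta=\tfrac12\im\bigl(\tfrac{\bar\Phi}{e}Z\cdot dZ\bigr).\]
Observe that $|\bar Z-\frac{\bar\Phi}eZ|^2=(e^2-|\Phi|^2)/e\le4\lambda$.
Also, $\sqrt\lambda$ is the minimum of $|dw_\tau(\xi)|$ over unit vectors $\xi$ in the $(e_1,e_2)$-plane; so it is a 1-Lipschitz function of $Z$.
Setting $\beta=\alpha-\theta$, we conclude that almost everywhere in $\Omega$
\begin{equation}\label{eq:bounds}
|\beta|\le C\sqrt\lambda\,|h|,\qquad|d\lambda|\le C\sqrt\lambda\,|h|,\qquad|de|+|d\Phi|\le C\sqrt e\,|h|.
\end{equation}

Let $\Pi$ be the intersection of $\Omega$ with a plane parallel to $e_1$ and $e_2$.
By Fubini's theorem, for almost all $\Pi$ we have $g\in W^{1,2}_{\mathrm{loc}}(\Pi)$ and $|h|\in L^2_{\mathrm{loc}}(\Pi)$, the bounds \eqref{eq:bounds} hold almost everywhere on $\Pi$, and $d\alpha=(h\wedge h)(e_1,e_2)$ on $\Pi\setminus\Sigma$.
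Fix such a slice.
We will show that on all of $\Pi$ the distributions $d\theta$ and $d\beta$ are functions bounded by $C|h|^2$.
Then so is $d\alpha$.
Since $h=0$ on $\Sigma$, it follows that $d\alpha=(h\wedge h)(e_1,e_2)$ on $\Pi$, and integration over the slices finishes the proof.

\emph{The form $\theta$.}
The form $\theta_\eps=\im(\bar\Phi\,d\Phi)/(4e+\eps)$ is the pullback of a smooth form by the locally bounded $W^{1,2}$-map $(\Phi,e)$.
So $d\theta_\eps$ can be computed by the chain rule.
From $|\Phi|\le e$ and \eqref{eq:bounds} we get $|d\theta_\eps|\le C|h|^2$, with $C$ independent of $\eps$.
Since $\theta_\eps\to\theta$ in $L^2_{\mathrm{loc}}$, the same bound holds for $d\theta$.

\emph{The form $\beta$.}
On $\Pi\setminus\Sigma$ we have $d\beta=f$, where $f=(h\wedge h)(e_1,e_2)-d\theta$.
This equation extends across the isolated points of $\Sigma\cap\Pi$.
Indeed, $\beta\in L^2_{\mathrm{loc}}$, $f\in L^1_{\mathrm{loc}}$, and a point in the plane can be cut off by functions with arbitrarily small Dirichlet integral.

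Let $\Sigma'$ be the closed set of the remaining points of $\Sigma\cap\Pi$.
Since $w$ is constant on $\Sigma$, Lemma~\ref{lem:fine} implies that $\lambda=0$ at every point of $\Sigma'$.
The function $\lambda$ is upper semicontinuous, so the bounded $W^{1,2}_{\mathrm{loc}}$-function
\[\chi_\eps=\min\{1,\max\{0,\lambda/\eps-1\}\}\]
vanishes in a neighborhood of $\Sigma'$.
Therefore $d(\chi_\eps\beta)=\chi_\eps f+d\chi_\eps\wedge\beta$ on all of $\Pi$.
By \eqref{eq:bounds}, the last term is bounded by $C|h|^2$; it vanishes almost everywhere outside the set $\{\eps<\lambda<2\eps\}$.
Hence it tends to zero in $L^1_{\mathrm{loc}}$ as $\eps\to0$.
Finally, $\chi_\eps\beta\to\beta$ since $\beta=0$ where $\lambda=0$.
It follows that $d\beta$ is a function and $|d\beta|\le|f|\le C|h|^2$.
\end{proof}

\section{Triangulating a body}\label{app:triang}

The next statement is a version of the approximation theorems sketched by Anton Petrunin in \cite[Section 3]{petrunin}.
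We need it for bodies, including their boundary, so we give a full proof.
As in his approach, the local models are convex spacelike polyhedra in a pseudo-Euclidean space.
In codimension one, the links of such polyhedra were studied by Igor Rivin and Craig Hodgson \cite{RH}, and by Ruth Charney and Michael Davis \cite{CD}.

\begin{proposition}\label{prop:triang}
Any body $N\subset\RR^m$, $m\ge2$, with $R^N\prec0$ is a Gromov--Hausdorff limit of compact polyhedral $\CAT(0)$ spaces.
\end{proposition}

We say that a function is \emph{bent} along a polyhedral decomposition of $\RR^m$ if it is convex and its maximal domains of linearity are exactly the $m$-dimensional cells.

\begin{lemma}\label{lem:fan}
Let $F_0,F_1,\dots,F_K$, $K\ge1$, vanish at the origin and be bent along a complete simplicial fan in $\RR^m$.
Then there is $\eps>0$ with the following property.
Suppose $0<s<\eps$ and $g$ is a polyhedral metric that is constant on each cone of the fan and satisfies
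\begin{equation}\label{eq:model}
\Bigl|g-I+s\sum_{k=1}^KdF_k^2\Bigr|\le\eps s.
\end{equation}
Then
\begin{enumerate}[(a)]
\item the function $F_0+\ell+E$ is $g$-convex if $\ell$ is linear, $s|\ell|\le\eps$, and $E$ is $\eps$-Lipschitz and linear on each cone;
\item the metric $g$ is locally $\CAT(0)$.
\end{enumerate}
The same $\eps$ works for all small perturbations of the fan and the functions.
\end{lemma}

\begin{proof}
The positive constants $c$ and $C$ below are locally uniform in the fan and the functions; they do not depend on $\eps$ and $s$.

Let $\tau$ be a cone of the fan and $\nu$ the Euclidean distance to its linear span.
Identify the tangent cone at an interior point of $\tau$ with $\RR^m$, and denote by $F^\tau_k$ the directional derivative of $F_k$ at this point.
If $\ell_k$ is the average of the linear pieces of $F_k^\tau$, then
\begin{equation}\label{eq:bent}
F_k^\tau-\ell_k\ge c\,\nu.
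\end{equation}

Suppose a $g$-geodesic passes through this point, and let $a$ and $b$ be its two outgoing $g$-unit vectors.
Split them as $a=a^\top+a^\perp$ and $b=b^\top+b^\perp$, into parts tangent and $g$-orthogonal to $\tau$.
Then $a^\top+b^\top=0$, and $a^\perp$, $b^\perp$ have equal $g$-length, comparable to $\nu(a)$.
If they do not vanish, then they make $g$-angle $\pi$.
The space of directions is $(1+Cs)$-bi-Lipschitz to the round sphere, so the Euclidean angle between them is at least $\pi-Cs$.
Together with \eqref{eq:bent}, this gives
\begin{equation}\label{eq:break}
|a+b|\le Cs\,\nu(a),\qquad F_k^\tau(a)+F_k^\tau(b)\ge c\,\nu(a).
\end{equation}

\emph{(a).}
Geodesics are broken lines.
At a break, the derivative of $E$ jumps by $E^\tau(a^\perp)+E^\tau(b^\perp)\ge-C\eps\,\nu(a)$.
By \eqref{eq:break}, the derivative of $F_0+\ell+E$ jumps by at least $(c-C\eps)\,\nu(a)\ge0$.

\emph{(b).}
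By the link criterion \cite[II.5]{BH}, it is enough to show that the link of no cone $\tau$ has a closed geodesic of length $L<2\pi$.
Suppose it has one.
Regard it as a closed curve $y$ in $\RR^m$, $g$-orthogonal to $\tau$, with $g(y,y)=g(y',y')=1$.
Set $\phi_k=F_k^\tau\circ y$.
The distributions
\[\mu=y''+y\qquad\text{and}\qquad\mu_k=\phi_k''+\phi_k\]
are measures concentrated at the finitely many breaks of $y$.
The cone over $y$ is locally a convex flat sector, so \eqref{eq:break} applies at each break, for the corresponding cone containing $\tau$.
Hence $\mu_k\ge0$ and $|\mu|\le Cs\,\mu_k$.
Since $\int d\mu_k=\int\phi_k\le CL$, the total variation of $\mu$ is at most $CsL$.
In particular, the mean value $\bar y=\frac1L\int d\mu$ of $y$ satisfies $|\bar y|\le Cs$.

We have $\nu(y)\ge\frac12$, so $\phi_k-\ell_k(y)\ge c$ by \eqref{eq:bent}.
Therefore $\int d\mu_k=\int\phi_k\ge(c-Cs)L$.
Integration by parts gives $\int\ell_k(y)\,d\mu_k=\int\phi_k\,\ell_k(d\mu)\ge-CsL$.
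So, for small $s$ and a smaller constant $c$,
\[\int(\phi_k^2-\phi_k'^2)=\int\phi_k\,d\mu_k\ge cL.\]
Apply \eqref{eq:model} to $y$ and $y'$, and then use Wirtinger's inequality.
We get
\[(c-C\eps)\,sL\le\int(|y|^2-|y'|^2)\le L\,|\bar y|^2\le Cs^2L,\]
which is impossible if $\eps$ is small.
\end{proof}

\begin{proof}[Proof of \ref{prop:triang}]
\emph{The triangulation.}
The cone $\cC$ is the closed convex hull of the tensors $B\wedge B$ with $B>0$.
By compactness, there are positive definite forms $B_1,\dots,B_K$ such that for every $x\in N$ the tensor $-R^N_x$ is interior to the cone generated by the $B_k\wedge B_k$, and $\Hess_x\rho$ is interior to the cone generated by the $B_k$.
This property survives a small change of the forms.

Let $G_k$ be the maximum of the affine functions tangent to $y\mapsto\frac12B_k(y,y)$ at the integer points; it differs from this quadratic function by a periodic one.
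The function $\sum G_k$ is bent along a periodic decomposition into bounded polytopes.
Choose a sublattice so sparse that no two vertices of one polytope are equivalent.
Perturb the values of $\sum G_k$ at the vertices slightly and generically, periodically with respect to the sublattice.
The lower convex envelope $\Psi$ of the new values is bent along a periodic triangulation $\cT$ that refines the decomposition.
For small $\eta>0$, set $F_k=G_k+\eta\Psi$ and replace $B_k$ by $B_k+\eta\sum_j B_j$.
Now each $F_k$ is bent along $\cT$, and
\[F_k(y)=\tfrac12B_k(y,y)+f_k(y)\]
with periodic $f_k$.
In a compact neighborhood $U$ of $N$, a partition of unity provides smooth positive functions $\lambda_k$ and $\kappa_k$ such that
\[R^N=-\sum\lambda_k\,B_k\wedge B_k,\qquad\Hess\rho=\sum\kappa_k\,B_k.\]

\emph{The edge lengths.}
For an edge $[vw]$ of $\cT$, set $e=v-w$ and
\begin{align*}
c_k(v,w)&=\tfrac1{12}B_k(e,e)^2+(f_k(v)+f_k(w))\,B_k(e,e)-(f_k(v)-f_k(w))^2,\\
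X_k(v)&=\bigl(\tfrac13B_k(v,v)+2f_k(v)\bigr)\,B_k(v,\cdot).
\end{align*}
Expanding in $e$ and $\frac12(v+w)$, one gets the identity
\begin{equation}\label{eq:identity}
\tfrac13(B_k\wedge B_k)(v,w)+c_k(v,w)=(X_k(v)-X_k(w))(e)-(F_k(v)-F_k(w))^2.
\end{equation}

For small $\delta>0$, consider the simplices of $\delta\cT$ that lie in $U$.
Give the edge $[\delta v\,\delta w]$ the length $l_{vw}$, and define a function $\rho_\delta$, linear on each simplex, by
\begin{align*}
l_{vw}^2&=d(\delta v,\delta w)^2+\delta^4\sum\lambda_k\bigl(\delta\tfrac{v+w}2\bigr)\,c_k(v,w),\\
\rho_\delta(\delta v)&=\rho(\delta v)+\delta^2\sum\kappa_k(\delta v)\,f_k(v);
\end{align*}
here $d$ is the Riemannian distance.
The quantities $c_k$ and $f_k$ are bounded.
So we get a polyhedral metric $g_\delta$; as $\delta\to0$, we have $g_\delta\to g$ uniformly and $\rho_\delta\to\rho$ in the Lipschitz norm.

\emph{The stars.}
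Choose a vertex $x$ of $\delta\cT$ whose star lies in $U$, and move the origin to it.
We keep the values $f_k(v)$, so $c_k$ does not change and $F_k$ changes by an affine function.
For the vertices $\delta v$ of the star, set $y_v=\delta^{-1}\exp_x^{-1}(\delta v)=v+O(\delta)$.
With norms taken in $g_x$, the standard expansion of the distance reads
\[\delta^{-2}d(\delta v,\delta w)^2=|y_v-y_w|^2-\tfrac13\delta^2R^N_x(v,w)+O(\delta^3).\]
Use $g_x$ to view $X_k(v)$ as a vector, and set $\hat y_v=y_v+\frac12\delta^2\sum\lambda_k(x)X_k(v)$.
Then \eqref{eq:identity} and Taylor's formula give
\begin{align*}
\delta^{-2}\,l_{vw}^2&=|\hat y_v-\hat y_w|^2-\delta^2\sum\lambda_k(x)\,(F_k(v)-F_k(w))^2+O(\delta^3),\\
\delta^{-2}\rho_\delta(\delta v)&=\delta^{-2}\rho(x)+\delta^{-1}d_x\rho(\hat y_v)+\sum\kappa_k(x)\,F_k(v)+O(\delta).
\end{align*}

Transfer the functions $F_k-F_k(0)$ to the fan spanned by the vectors $\hat y_v$, keeping their values at the vertices.
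We are in the situation of \ref{lem:fan} with $s=\delta^2$; the roles of $F_k$ and $F_0$ are played by $\sqrt{\lambda_k(x)}\,F_k$ and $\sum\kappa_k(x)F_k$.
Up to an error $O(\delta)$, the inner product $g_x$, the fan, and the functions run over a compact family.
Therefore, for all small $\delta$, the metric $g_\delta$ is locally $\CAT(0)$ and $\rho_\delta$ is locally convex in a fixed neighborhood of $N$.

\emph{The polyhedron.}
The set $\cP_\delta=\{\rho_\delta\le0\}$ is a compact locally convex polyhedron; so it is locally $\CAT(0)$ in its length metric.
In a collar of $\partial N$, it is the subgraph of a function whose Lipschitz norm tends to zero.
Hence $\cP_\delta$ is $(1+o(1))$-bi-Lipschitz homeomorphic to $N$.
In particular, it is simply connected, and by the Cartan--Hadamard theorem \cite[II.4]{BH} it is $\CAT(0)$.
\end{proof}

\end{document}
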